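# Universality of polynomial zeros under repeated differentiation and heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n$ be complex polynomials of degree $n$ whose zeros have limiting distribution $\mu$. Suppose that $\mu$ is singular to arclength on every rectifiable curve, as is the case when $\mu$ has a planar density. We prove that the zeros of the $\lfloor tn\rfloor$-th derivatives have a limiting distribution depending only on $\mu$ and $t$, and we give a minimax formula for it. The same holds for the holomorphic heat flow at all complex times. This proves the universality conjectures for both flows. For independent, identically distributed roots, the same formulas hold almost surely for every probability measure $\mu$.

## 1. Introduction

Write $\mu_P$ for the normalized zero-counting measure of a polynomial $P$. Suppose $\deg P_n=n$ and $\mu_{P_n}\to\mu$ weakly. Does $\mu$ determine the limiting zero distributions of

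$$P_n^{(\lfloor tn\rfloor)}\qquad\text{and}\qquad \exp\Big(-\frac{\tau}{2n}\partial^2\Big)P_n\ ?$$

Some hypothesis is needed. Kac polynomials and $z^n-1$ have the same $\mu$, but their derivatives behave differently.

For differentiation, the *universality conjecture* predicts an explicit limit for every sequence $P_n$ when $\mu$ is rotationally invariant and, for instance, absolutely continuous. It grew out of [OS, HK] and is stated in [HP, §1.1]. For the heat flow, Hall and Ho [HH] conjectured that for regular $\mu$ and small $\tau$ the limit is an explicit push-forward of $\mu$.

### Previous results

For real roots both flows are described by free convolutions; see [HK] and the references in [J]. For complex roots the best previous results concern special families.

- Polynomials with independent coefficients are treated in [FY, HHJK].
- Powers of a fixed polynomial are treated in [BHS, HJK].
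- Derivatives of $p(z^m)$, where $p$ has nonnegative roots, are treated by Galligo, Najnudel and Vu and by Hall and Perales; see [NV, HP].
- For i.i.d. roots, O'Rourke [O] and Jalowy [J] found the limit after $\lfloor tn\rfloor$ derivatives when $\mu$ is rotationally invariant and satisfies a logarithmic moment condition. Jalowy also treats some nonradial laws under a uniqueness hypothesis, and the heat flow for small times when the Cauchy transform of $\mu$ is Lipschitz. Zhu [Z] settled the case of $o(n)$ derivatives for every $\mu$.
- Assiotis [A] treats the heat flow for two families of Gaussian random matrices.

For general sequences, [MR] identifies the limiting Cauchy transform of the derivatives in an exterior region. This does not determine a planar measure.

### New results

We normalize the Laplacian by $\Delta\log|w|=\delta_0$. For a probability measure $\mu$ on $\mathbb C$, put

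$$u(w)=u_\mu(w)=\int\log\frac{|w-x|}{1+|x|}\,d\mu(x).$$

This function is subharmonic and $\Delta u=\mu$. No moment condition is needed. For $0\le t<1$ and $\tau\in\mathbb C\setminus\{0\}$, define

$$V_t(z)=\inf_\gamma\ \sup_{w\in\gamma}\ \big\{u(w)-t\log|w-z|\big\},\tag{1}$$

$$W_\tau(z)=\inf_\gamma\ \sup_{w\in\gamma}\ \Big\{u(w)+\operatorname{Re}\frac{(w-z)^2}{2\tau}\Big\}.\tag{2}$$

In (1), $\gamma$ ranges over piecewise smooth Jordan curves surrounding $z$. In (2), it ranges over polygonal paths whose two ends are rays in the opposite directions $\pm i\sqrt\tau$.

Call a positive measure *rectifiable* if it is carried by countably many rectifiable curves and is absolutely continuous with respect to length $\mathcal H^1$. Call it *purely unrectifiable* if it is singular to every rectifiable measure. Every finite measure is the sum of one measure of each kind.

Measures with a planar density are purely unrectifiable. So are atomic measures, all measures carried by sets of zero length, and sums of these.

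**Theorem 1.** *Let $\mu$ be a purely unrectifiable probability measure. Let $P_n$ be any polynomials of degree $n$ with $\mu_{P_n}\to\mu$ weakly.*

*(D) If $k_n/n\to t\in[0,1)$, the zero distribution of $P_n^{(k_n)}$ converges weakly to $(1-t)^{-1}\Delta V_t$.*

*(H) For every $\tau\ne0$, the zero distribution of $\exp(-\frac{\tau}{2n}\partial^2)P_n$ converges weakly to $\Delta W_\tau$.*

**Theorem 2.** *Let $\mu$ be any probability measure on $\mathbb C$. Then $V_t$ and $W_\tau$ are subharmonic. If $X_1,X_2,\dots$ are independent with law $\mu$, then (D) and (H) hold almost surely for $P_n(w)=\prod_{j\le n}(w-X_j)$, for each fixed sequence $(k_n)$ and each fixed $\tau$.*

The conjectured formulas follow. In the radial case we obtain the exact condition for universality.

**Corollary 3.** *Let $\mu$ be rotationally invariant, and put $\alpha(\rho)=\mu(|w|\le\rho)$. The following are equivalent.*

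*(i) $\mu$ gives no mass to any circle $|w|=\rho$ with $\rho>0$.*

*(ii) For each $t\in(0,1)$, the zeros of $P_n^{(\lfloor tn\rfloor)}$ have one and the same limiting distribution $\nu_t$ for all sequences with $\mu_{P_n}\to\mu$.*

*In that case $\nu_t$ is rotationally invariant, and*

$$(1-t)\,\nu_t\Big(|z|\le\rho\Big(1-\frac t{\alpha(\rho)}\Big)\Big)=\alpha(\rho)-t\qquad\text{whenever }\rho>0,\ \alpha(\rho)>t.\tag{3}$$

**Corollary 4.** *Suppose $m(w)=\int(w-x)^{-1}d\mu(x)$ is $L$-Lipschitz and $|\tau|L<1$. For every sequence with $\mu_{P_n}\to\mu$, the limit in (H) is the push-forward of $\mu$ under $w\mapsto w+\tau m(w)$.*

We also obtain the additive random-matrix conjecture of [HH] for arbitrary bounded deterministic sources and nondegenerate covariances. Let $Z_n(s,c)$ be the centered elliptic Gaussian matrix with

$$\mathbb E\,Z_{ij}\overline{Z_{kl}}=\tfrac sn\delta_{ik}\delta_{jl},\qquad \mathbb E\,Z_{ij}Z_{kl}=\tfrac cn\delta_{il}\delta_{jk},$$

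taken independently for different $n$.

**Corollary 5.** *Let $M_n$ be deterministic $n\times n$ matrices of uniformly bounded norm that converge in $*$-moments. Let $|c_0|,|c_1|<s$. Almost surely, the zeros of*

$$\exp\Big(-\frac{c_1-c_0}{2n}\partial_z^2\Big)\det\big(z-M_n-Z_n(s,c_0)\big)$$

*have the same limiting distribution as the eigenvalues of $M_n+Z_n(s,c_1)$.*

For nondegenerate target covariances, this was known for scalar and elliptic Gaussian sources [A].

### Method

We start from the comparison of potentials used by Henriksen, Petersen and Uhre [HPU] for derivatives of fixed order, which builds on [BG, T]. They compare subharmonic limits of normalized logarithms. Their key step is a gluing lemma: competing potentials must coincide when $\mu$ does not charge the interface between them.

We prove an analogous statement for the two halves of the Taylor series of $P_n$, split as in Ostrowski's theory of overconvergence. Our gluing statement, Proposition 7, shows that a corner between the potentials of the two halves would put rectifiable mass into $\mu$. Since $V_0=u$, the case $t=0$ of Theorem 1 also gives $\mu_{P_n^{(k_n)}}\to\mu$ for all $k_n=o(n)$ and purely unrectifiable $\mu$, without the centering hypothesis of [HPU].

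Theorem 2 is deduced from Theorem 1 by a Lindeberg replacement argument. Saddle-point integrals were used for polynomial powers in [BHS, HJK], and a perturbation of the root law is used in [J].

## 2. Tools

For holomorphic functions $F_n$ on a domain, write $F_n\rightsquigarrow A$ if $\frac1n\log|F_n|$ converges in $L^1_{\rm loc}$ to the subharmonic function $A$. We allow $A\equiv-\infty$, meaning locally uniform divergence to $-\infty$. The index $n$ may run through any infinite set of integers.

We use the following standard facts; see [Hö, §3.2] and [R].

**(P1)** If $\frac1n\log|F_n|$ is locally uniformly bounded above, then $F_n\rightsquigarrow A$ along a subsequence. If $F_n\rightsquigarrow A$, Hartogs' lemma gives
$$\limsup_n\ \max_K\big(\tfrac1n\log|F_n|-f\big)\le\max_K(A-f)$$
for compact $K$ and continuous $f$.

**(P2)** An inequality between subharmonic functions that holds almost everywhere holds everywhere.

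**(P3)** If $A$ is subharmonic near $x$ and $q<A(x)$, then $A\ge q$ on some arbitrarily small circles centered at $x$. This holds because $\{A<q\}$ is thin at $x$ [R, §5.4].

**(P4)** If $v\not\equiv-\infty$ is subharmonic on $\mathbb C$ and $v\le C+C\log(1+|z|)$, then $\max_{|z|\le R}v/\log R\to\Delta v(\mathbb C)$.

We also use two deeper theorems.

**Theorem A** (Eremenko–Fuglede–Sodin [EFS]). *For three δ-subharmonic functions in a planar domain, the Riesz charge of their minimum is at least the infimum of the Riesz charges of their pairwise minima. In particular, if the three pairwise minima are subharmonic, the minimum of all three has nonnegative Laplacian.*

**Theorem B** (Bishop [B]). *Let $\omega_1,\omega_2$ be harmonic measures of two disjoint planar domains. On any Borel set where they are mutually absolutely continuous, they are rectifiable. Equivalently, $\omega_1\wedge\omega_2$ is rectifiable.*

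## 3. The gluing principle

**Lemma 6.** *Let $A,B$ be locally bounded subharmonic functions on an open set. Then the negative part $\nu$ of $\Delta\min(A,B)$ is rectifiable.*

*Proof.* The statement is local. We may assume that $A,B$ are defined near the closed unit disc $\overline{\mathbb D}$, and prove it in $|w|<1/2$.

Subtract a common constant so that $A,B\le-1$ on $\overline{\mathbb D}$. Replace each function by its maximum with $K\log|w|$, for large $K$. This changes nothing in $|w|<1/2$. Now $A=-G\alpha$ and $B=-G\beta$, where $G$ denotes the Green potential in $\mathbb D$, and $\alpha,\beta$ are finite measures. They do not charge polar sets, since their potentials are bounded.

Put $d=A-B$ and $U_\pm=\{\pm d>0\}$. These Borel sets are relatively compact in $\mathbb D$. They need not be open.

*Step 1: $\nu$ is dominated by exit distributions from both sides.* Let $b_s$ be Brownian motion started at $y$. Let $T=\inf\{s>0:b_s\notin U_+\}$, and let $\omega_y^+$ be the law of $b_T$. Define $\omega^-_y$ in the same way using $U_-$. We use three classical facts [D]:

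- The function $s\mapsto d(b_s)$ is almost surely continuous.
- We have $\omega_y^+=\delta_y$ for all $y\notin U_+$ outside a polar set.
- By the symmetry of balayage, $\int G\beta\,d\omega_y^+=G\hat\beta(y)$, where $\hat\beta=\int\omega_x^+\,d\beta(x)$. The same holds for $\alpha$.

For $y\in U_+$, the first fact gives $T>0$ and $d(b_T)=0$. Hence $\max(d(y),0)=d(y)-\int d\;d\omega_y^+$ outside a polar set. Consequently, almost everywhere,
$$\min(A,B)=A-\max(d,0)=B+G\hat\beta-G\hat\alpha .$$
Thus $\Delta\min(A,B)=\beta-\hat\beta+\hat\alpha$. By the second fact, $\hat\beta\le\beta+\int_{U_+}\omega_y^+\,d\beta(y)$. This gives the first inequality below, and the second follows by symmetry:
$$\nu\le\int_{U_+}\omega_y^+\,d\beta(y),\qquad \nu\le\int_{U_-}\omega_y^-\,d\alpha(y).\tag{4}$$

*Step 2: passage to disjoint open sets.* Let $U_\pm^j$ be the union of the connected components of $U_\pm$ of diameter greater than $1/j$. Let $K_\pm^j$ be its closure, and put $S^j=K_+^j\cap K_-^j$. All these sets increase with $j$.

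Before it exits, a Brownian path from $y\in U_\pm$ is a nonconstant path in the component of $y$. So for all large $j$, we have $y\in U_\pm^j$ and $\omega_y^\pm$ is carried by $K^j_\pm$. By (4), $\nu$ is carried by $\bigcup_jS^j$.

Let $x\in U_+$ and choose $B(x)<q<A(x)$. Then $B<q$ near $x$. By (P3), some arbitrarily small circles about $x$ lie in $U_+$. A component of $U_-$ of diameter greater than $1/j$ cannot enter such a circle of radius less than $1/(2j)$. Thus $U_+\cap K_-^j=\emptyset$, and likewise $U_-\cap K_+^j=\emptyset$.

It follows that the disjoint open sets
$$\Omega_\pm^j=\{w\in\mathbb D:\operatorname{dist}(w,K_\pm^j)<\operatorname{dist}(w,K_\mp^j)\}$$
satisfy $U_\pm^j\subset\Omega_\pm^j$ and $\Omega^j_\pm\cap S^j=\emptyset$.

*Step 3: conclusion.* Fix $j_0$, and let $\sigma$ be the purely unrectifiable part of $\nu|_{S^{j_0}}$. It suffices to show that $\sigma=0$.

For $j\ge j_0$, let $h_\pm^j$ be a sum of harmonic measures of all components of $\Omega_\pm^j$, with positive summable weights. By Theorem B, $h_+^j\wedge h_-^j$ is rectifiable, hence singular to $\sigma$. So there are Borel sets $N_\pm^j\subset S^{j_0}$ with $h_\pm^j(N_\pm^j)=0$ whose union carries $\sigma$.

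Suppose a Brownian path from $y\in U_\pm^j$ exits $U_\pm$ at a point of $S^{j_0}$. By Step 2, it first exits $\Omega_\pm^j$ at that same moment. Hence $\omega_y^\pm(N_\pm^j)=0$ for $y\in U_\pm^j$. By (4),
$$\sigma(\mathbb D)\le\int_{U_+}\omega_y^+(N_+^j)\,d\beta(y)+\int_{U_-}\omega_y^-(N_-^j)\,d\alpha(y).$$
For each $y$ the integrand vanishes for large $j$. Dominated convergence gives $\sigma=0$. ∎

**Proposition 7.** *Suppose that on a planar domain*
$$F_n^+\rightsquigarrow A,\qquad F_n^-\rightsquigarrow B,\qquad F_n^++F_n^-\rightsquigarrow\phi\not\equiv-\infty.$$
*Then $\phi\le\max(A,B)$. If $\Delta\phi$ is purely unrectifiable, then $\min(A,B)$ is subharmonic or identically $-\infty$.*

*Proof.* By the triangle inequality and (P2), each of $A,B,\phi$ is at most the maximum of the other two. This proves the first claim. It also shows that any two of the three functions have the same maximum $S$.

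For the second claim we may assume $A,B\not\equiv-\infty$. Put $M=\min(A,B)$. For any two $g,h$ of the three functions, $\min(g+S,h+S)=g+h$ is subharmonic. By Theorem A, the function
$$\min(A,B,\phi)+S=M+\phi$$
agrees almost everywhere with a subharmonic function. To check the displayed identity, note that at each point either $\phi=S$ or $A=B=S$. This use of Theorem A goes back to Eremenko and Sodin's potential-theoretic proof of Nevanlinna's second main theorem.

Put $A_N=\max(A,-N)$ and $B_N=\max(B,-N)$, and let $M_N=\min(A_N,B_N)=\max(M,-N)$. Then
$$M_N+\phi=\max(M+\phi,\ \phi-N)$$
also has nonnegative Laplacian. So the negative part of $\Delta M_N$ is at most $\Delta\phi$. It is rectifiable by Lemma 6, and therefore it is zero.

Thus $M_N$ agrees almost everywhere with a subharmonic function $\widetilde M$. By (P2), $\widetilde M+\max(A_N,B_N)=A_N+B_N$ everywhere, so $\widetilde M=M_N$ everywhere. Finally, $M_N$ decreases to $M$. ∎

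## 4. Proof of Theorem 1

Multiplying by constants, we may assume that
$$P_n(w)=\prod_{j=1}^n\frac{w-x_{n,j}}{1+|x_{n,j}|}.\tag{5}$$
Then $|P_n(w)|\le(1+|w|)^n$. Integrating $\log\frac{|w-x|}{1+|x|}$ against a test function of $w$ gives a bounded continuous function of $x$. So weak convergence and (P1) give $P_n\rightsquigarrow u$.

In case (D), put $Q_n=P_n^{(k_n)}/k_n!$ and $V=V_t$. In case (H), put $Q_n=\exp(-\frac\tau{2n}\partial^2)P_n$ and $V=W_\tau$.

**Proposition 8.** *Let $\mu$ be any probability measure, and let $\mu_{P_n}\to\mu$. Then $|Q_n(z)|\le C^n(1+|z|)^n$. Every subsequential limit $Q_n\rightsquigarrow v$ has the following properties.*

*(a) $v\le V$.*

*(b) $v\not\equiv-\infty$, and the mass of $\Delta v$ is $1-t$ in case (D) and $1$ in case (H).*

*(c) If $\mu$ is purely unrectifiable, then $v\ge V$.*

This implies Theorem 1. Indeed, (a), (c) and (P1) give $Q_n\rightsquigarrow V$. Taking Laplacians gives vague convergence of the zero measures, and (b) makes the convergence weak.

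In (b) it suffices to bound the mass from below, because mass cannot increase in a vague limit.

### Proof of Proposition 8 for differentiation

Write $k=k_n$. Fix $z$, and put $\phi(w)=u(w)-t\log|w-z|$. Cauchy's formula reads
$$Q_n(z')=\frac1{2\pi i}\oint_\gamma\frac{P_n(w)}{(w-z')^{k+1}}\,dw .$$
A circle of radius one about $z'$ gives $|Q_n(z')|\le(2+|z'|)^n$.

**(a)** Let $\gamma$ surround $z$, and let $c>\sup_\gamma\phi$. By (P1), $|P_n(w)|\,|w-z'|^{-k}\le e^{nc}$ for all $w\in\gamma$, all $z'$ in a fixed neighborhood of $z$, and all large $n$. Hence $v(z)\le c$.

**(b)** Write $P_n(w)=\sum_ja_j(w-z)^j$, and split
$$\frac{P_n(w)}{(w-z)^k}=F_n^+(w)+F_n^-(w),$$
where
$$F_n^+(w)=\sum_{j\ge k}a_j(w-z)^{j-k},\qquad F_n^-(w)=\sum_{j<k}a_j(w-z)^{j-k}.$$
We have $|a_j|\le(2+|z|)^n$. So along a further subsequence, $F_n^+\rightsquigarrow A$ on $\mathbb C$ and $F_n^-\rightsquigarrow B$ on $\widehat{\mathbb C}\setminus\{z\}$. In particular, $B\le C_0$ on $|w-z|\ge1$ for some constant $C_0$. Also $F_n^++F_n^-\rightsquigarrow\phi$ on $\mathbb C\setminus\{z\}$.

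If $k=0$, then $F^+_n=Q_n$. Otherwise, Taylor's formula gives
$$F_n^+(w)=\int_0^1k(1-s)^{k-1}\,Q_n\big(z+s(w-z)\big)\,ds .$$
So $F_n^+(w)$ is an average of values of $Q_n$ on the segment $[z,w]$. By (P1),
$$A(w)\le\max_{|\zeta-z|\le r}v(\zeta)\quad\text{for }|w-z|<r,\qquad\text{and hence}\qquad A(z)\le v(z).\tag{6}$$
By (P4),
$$\max_{|w-z|=R}\phi=(1-t+o(1))\log R\qquad(R\to\infty).\tag{7}$$
Since $\phi\le\max(A,B)$, (6) bounds the left side of (7) by $\max\big(C_0,\max_{|\zeta-z|\le2R}v\big)$. Now (P4) gives (b).

**(c)** On $\mathbb C\setminus\{z\}$ we have $\Delta\phi=\mu$. By Proposition 7, $\min(A,B)$ is subharmonic there, or identically $-\infty$. It is bounded above: use $A$ for $|w-z|\le1$ and $B$ for $|w-z|\ge1$. By Liouville's theorem for subharmonic functions,
$$\min(A,B)\equiv c_*\in[-\infty,\infty).$$
Upper semicontinuity and (6) give $c_*\le A(z)\le v(z)$.

We claim that $B(\infty)\le c_*$. Otherwise (P3), applied at $\infty$, gives arbitrarily large circles $|w-z|=R$ on which $B>c_*$. On these circles $A=c_*$, so $\phi\le B\le C_0$. This contradicts (7).

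Fix $c>v(z)$. By the claim, the set $K_0=\{z\}\cup\{B\ge c\}$ is compact in $\mathbb C$. The closed set $K_1=\{A\ge c\}$ is disjoint from it. Hence some Jordan curve $\gamma$ surrounds $z$ and avoids $K_0\cup K_1$: take a boundary curve of a sufficiently small polygonal neighborhood of $K_0$.

On $\gamma$ we have $\phi\le\max(A,B)<c$. Therefore $V_t(z)\le c$. Let $c\downarrow v(z)$. ∎

### Proof of Proposition 8 for the heat flow

By a rotation we may assume $\tau>0$. Put $\kappa_n=\sqrt{n/(2\pi\tau)}$, and let $\xi$ be a standard real Gaussian variable. Then
$$Q_n(z)=\mathbb E\,P_n\big(z+i\sqrt{\tau/n}\,\xi\big),\qquad P_n(w)=\mathbb E\,Q_n\big(w+\sqrt{\tau/n}\,\xi\big).\tag{8}$$
The first identity gives
$$|Q_n(z)|\le(1+|z|)^n\,\mathbb E\,e^{\sqrt{\tau n}|\xi|}\le2e^{\tau n/2}(1+|z|)^n.\tag{9}$$
Fix $z$, and put $\phi(w)=u(w)+\operatorname{Re}\big((w-z)^2\big)/(2\tau)$.

**(a)** By (8) and Cauchy's theorem, every admissible path $\gamma$, oriented upward, satisfies
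$$Q_n(z')=\frac{\kappa_n}i\int_\gamma P_n(w)\,e^{n(w-z')^2/(2\tau)}\,dw .$$
Let $c>\sup_\gamma\phi$, and let $z'$ lie in a small neighborhood of $z$. Far out on the vertical ends of $\gamma$, the bound $|P_n(w)|\le(1+|w|)^n$ shows that the integrand has modulus at most $e^{n(c-|w|)}$. On the remaining compact part, (P1) bounds it by $e^{nc}$ for large $n$. Hence $v(z)\le c$.

**(b)** For $|w|\le R$, the second identity in (8) and the bound (9) give
$$|P_n(w)|\le\max_{|\zeta|\le2R}|Q_n(\zeta)|+2\kappa_n\int_{|s|>R}e^{n[\tau/2+\log(1+2|s|)-s^2/(2\tau)]}\,ds .$$
For large $R$ the bracket is at most $-s^2/(4\tau)$, so the last term is at most $3$. Thus $u\le\max(0,\max_{|\zeta|\le2R}v)$ on $|w|<R$. Now (P4) gives (b).

**(c)** Define the entire functions
$$F_n^\pm(w)=\kappa_n\int_{\pm s>0}Q_n(z+s)\exp\Big(\frac n\tau\Big[s(w-z)-\frac{s^2}2\Big]\Big)ds .$$
By (8) and analytic continuation,
$$F_n^+(w)+F_n^-(w)=P_n(w)\,e^{n(w-z)^2/(2\tau)}.$$
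So $F_n^++F_n^-\rightsquigarrow\phi$, and $\Delta\phi=\mu$.

Fix $c>v(z)$. There is $L>0$ such that, for all large $n$,
$$|Q_n(z+s)|\le e^{n(c+L|s|/\tau)}\qquad(s\in\mathbb R).$$
For small $|s|$ this follows from (P1), and for the remaining $s$ it follows from (9). Gaussian integration now gives
$$\frac1n\log|F_n^\pm(w)|\le c+\frac1{2\tau}\max\big(0,\ L\pm\operatorname{Re}(w-z)\big)^2 .\tag{10}$$

Pass to a subsequence with $F_n^+\rightsquigarrow A$ and $F_n^-\rightsquigarrow B$. By (10):

- $A\le c$ on $\operatorname{Re}(w-z)<-L$;
- $B\le c$ on $\operatorname{Re}(w-z)>L$;
- $\min(A,B)$ is bounded above on $\mathbb C$.

Proposition 7 and Liouville's theorem show that $\min(A,B)$ is constant. Therefore $\min(A,B)\le c$ everywhere.

Consider the strip $|\operatorname{Re}(w-z)|\le L+1$. Choose $Y$ so large that $\phi<c$ on the part of the strip where $|\operatorname{Im}(w-z)|\ge Y$. Let $\mathcal R$ be the closed rectangle in the strip where $|\operatorname{Im}(w-z)|\le Y$. For $c'>c$, the compact sets
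$$(\text{left side of }\mathcal R)\cup\big(\mathcal R\cap\{B\ge c'\}\big),\qquad(\text{right side of }\mathcal R)\cup\big(\mathcal R\cap\{A\ge c'\}\big)$$
are disjoint. So a polygonal path in $\mathcal R$ joins the bottom to the top and avoids both: follow the boundary of a small polygonal neighborhood of the first set.

On this path $\phi\le\max(A,B)<c'$. Extending it by vertical rays gives $W_\tau(z)\le c'$. Let $c'\downarrow c$, and then $c\downarrow v(z)$. ∎

## 5. Proof of Theorem 2

We treat both flows together, and write $V^\mu$ for the relevant minimax function. For $\mathbf x\in\mathbb C^n$, let $Q_{\mathbf x}$ be the polynomial $Q_n$ obtained from (5) with roots $\mathbf x$. Put $\mathbf X=(X_1,\dots,X_n)$. Let $\|\cdot\|_D$ be the supremum norm on a closed disc $D$.

**Claim.** *If $\ell<V^\mu(z)$ for some interior point $z$ of $D$, then $\mathbb P(\|Q_{\mathbf X}\|_D\le e^{n\ell})$ decays exponentially in $n$.*

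The Claim implies the theorem. Almost surely $\mu_{P_n}\to\mu$, so parts (a) and (b) of Proposition 8 apply. Apply Borel–Cantelli to all rational discs and all rational $\ell$. By (P1), almost surely every subsequential limit $v$ satisfies
$$\max_Dv\ge\sup_{\operatorname{int}D}V^\mu\qquad\text{for every rational disc }D.$$
Shrinking $D$ and using upper semicontinuity gives $v\ge V^\mu$. Hence $v=V^\mu$. So $V^\mu$ is subharmonic, and the zero measures converge weakly as in §4.

To prove the Claim, choose $\varepsilon\in(0,1)$ with $V^\mu(z)>\ell+4\varepsilon$.

*Step 1: smoothing the rectifiable part.* A rectifiable measure has finite upper linear density almost everywhere. We can therefore write
$$\mu=\lambda_0+\sum_{j\ge1}\lambda_j ,$$
where $\lambda_0$ is purely unrectifiable, and each $\lambda_j$ with $j\ge1$ has bounded support and satisfies
$$\lambda_j(|x-\zeta|\le r)\le C_jr\qquad(\zeta\in\mathbb C,\ r>0).\tag{11}$$
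We omit zero terms from the sum.

Let $\lambda_j'$ be the convolution of $\lambda_j$ with the uniform law on $|x|\le\eta_j$, where $0<\eta_j\le\varepsilon$ is chosen below. Then $\mu'=\lambda_0+\sum_{j\ge1}\lambda_j'$ is purely unrectifiable.

As functions of $x$, $\log|w-x|$ is subharmonic and $\log(1+|x|)$ is $1$-Lipschitz. Hence $u_{\mu'}\ge u_\mu-\varepsilon$, and so
$$V^{\mu'}(z)>\ell+3\varepsilon.\tag{12}$$

*Step 2: replacing one root.* Let $a,b$ be vectors in a complex normed space, and let $0<\theta\le\frac12$. Put
$$g(x)=\frac{\|xa+b\|}{1+|x|},\qquad\psi(x)=\min\{1,g(x)^{-\theta}\}.$$
We show that the $\eta_j$ can be chosen, independently of $a$, $b$, $\theta$ and the normed space, so that
$$\int\psi\,d\mu\le(1+\varepsilon\theta)\int\psi\,d\mu'.\tag{13}$$

The case $a=b=0$ is trivial. Otherwise, let $\zeta$ minimize $\|xa+b\|$. The triangle inequality gives $\|a\|\,|x-\zeta|\le2\|xa+b\|$. So for $x\ne\zeta$ and $|y-x|\le r$,
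$$\frac{g(y)}{g(x)}\le H(x,r):=(1+r)\Big(1+\frac{2r}{|x-\zeta|}\Big).$$
Consequently $\psi(x)\le H(x,r)^\theta\,\psi(y)$.

Fix $j\ge1$. Choose a disc containing the $1$-neighborhood of $\operatorname{supp}\lambda_j$. Let $R_j$ be its diameter, and let $\psi_j$ be the infimum of $\psi$ on it. For $x\in\operatorname{supp}\lambda_j\setminus\{\zeta\}$ and $|y-x|\le\eta_j$,
$$\begin{aligned}\psi(x)-\psi(y)&\le\psi(x)\big(1-H(x,\eta_j)^{-\theta}\big)\\&\le\theta\,\psi_j\,H(x,R_j)^{1/2}\log H(x,\eta_j)\\&\le C_j'\,\theta\,\psi_j\,\eta_j^{1/4}\big(1+|x-\zeta|^{-3/4}\big).\end{aligned}$$
The last line uses $\log(1+s)\le4s^{1/4}$, and $C_j'$ depends only on $R_j$.

By (11), $\int|x-\zeta|^{-3/4}d\lambda_j(x)$ is bounded uniformly in $\zeta$. So if $\eta_j$ is small enough, depending only on $\lambda_j$ and $\varepsilon$, then
$$\int\psi\,d\lambda_j-\int\psi\,d\lambda_j'\le\varepsilon\theta\,\psi_j\,\lambda_j(\mathbb C)\le\varepsilon\theta\int\psi\,d\lambda_j'.$$
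Summing over $j$ proves (13).

*Step 3: replacing all roots.* Let $\mathbf X'$ have law $(\mu')^{\otimes n}$, and put
$$\Psi(\mathbf x)=\min\big\{1,\ (e^{-n\ell}\|Q_{\mathbf x}\|_D)^{-\theta}\big\}.$$
Both flows are linear operators, so $\Psi$ has the form of $\psi$ in each variable separately. Applying (13) $n$ times gives
$$\mathbb P\big(\|Q_{\mathbf X}\|_D\le e^{n\ell}\big)\le\mathbb E\,\Psi(\mathbf X)\le e^{\varepsilon\theta n}\,\mathbb E\,\Psi(\mathbf X').\tag{14}$$

There are a weak neighborhood $\mathcal N$ of $\mu'$ and an integer $n_0$ with the following property. Whenever $n\ge n_0$ and the empirical measure of $\mathbf x$ lies in $\mathcal N$, we have $\|Q_{\mathbf x}\|_D\ge e^{n(\ell+2\varepsilon)}$. Otherwise there would be a sequence of counterexamples with $n\to\infty$ and empirical measures tending to $\mu'$. Proposition 8 would then give $V^{\mu'}(z)\le\ell+2\varepsilon$, contrary to (12).

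Apply Hoeffding's inequality to finitely many bounded continuous test functions. It shows that the empirical measure of $\mathbf X'$ lies outside $\mathcal N$ with probability at most $Ce^{-\kappa n}$, where $\kappa>0$ does not depend on $\theta$. Thus
$$\mathbb E\,\Psi(\mathbf X')\le Ce^{-\kappa n}+e^{-2\varepsilon\theta n}\qquad(n\ge n_0).$$
Take $\theta=\min\{\frac12,\frac\kappa{2\varepsilon}\}$. The right side of (14) is then at most $(C+1)e^{-\varepsilon\theta n}$. This proves the Claim. ∎

## 6. Proofs of the corollaries

### Corollary 3

Let $\mu$ be any rotationally invariant probability measure. Then $u$ and $V_t$ are radial. Every curve surrounding a point $r\ge0$ meets the ray $(r,\infty)$, and the circles $|w|=\rho>r$ are admissible in (1). Hence
$$V_t(r)=\inf_{\rho>r}\big\{u(\rho)-t\log(\rho-r)\big\}.\tag{15}$$

Assume (i). A rectifiable curve $\Gamma$ meets all but countably many circles $|w|=\rho$ in sets of zero length. Therefore $\mu(\Gamma\setminus\{0\})=0$. So $\mu$ is purely unrectifiable, and Theorem 1 gives (ii).

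Moreover, $\alpha$ is continuous and $\rho u'(\rho)=\alpha(\rho)$. For $r>0$, the infimum in (15) is attained at the unique $\rho$ with $\alpha(\rho)(1-r/\rho)=t$. Differentiating (15) gives
$$(1-t)\,\nu_t(|z|\le r)=rV_t'(r)=\frac{tr}{\rho-r}=\alpha(\rho)-t .$$
This is (3).

Now suppose that (i) fails. After scaling, $a:=\mu(|w|<1)<b:=\mu(|w|\le1)$. Choose polynomials as follows:

- $p_n$ is monic of degree $\lfloor an\rfloor$, with zeros in $|w|<1$;
- $q_n$ has degree $n-\lfloor bn\rfloor$, with $q_n(0)=1$ and zeros in $|w|>1$;
- their zero-counting measures, divided by $n$, tend to the corresponding restrictions of $\mu$.

Then $p_n\rightsquigarrow u_1$ and $w^{\lfloor bn\rfloor}q_n\rightsquigarrow u_2$, where
$$u_1=\int_{|x|<1}\log\max(|w|,|x|)\,d\mu(x),\qquad u_2=b\log|w|+\int_{|x|>1}\log^+\Big|\frac wx\Big|\,d\mu(x).$$
We have $u_1>u_2$ for $0<|w|<1$, and $u_1<u_2$ for $|w|>1$. Therefore
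$$P_n:=p_n+w^{\lfloor bn\rfloor}q_n\rightsquigarrow\max(u_1,u_2)=u+\text{const},$$
and so $\mu_{P_n}\to\mu$.

For $a<t<b$, the polynomial $P_n^{(\lfloor tn\rfloor)}$ vanishes at $0$ to order $(b-t)n+O(1)$. On the other hand, (15) gives $V_t(0)=u(1)>-\infty$. So the limit for i.i.d. roots, given by Theorem 2, has no atom at $0$. Thus (ii) fails. ∎

### Corollary 4

By a rotation we may assume $\tau>0$. The measure $\mu$ has the bounded density $f=\bar\partial m/\pi$, so Theorem 1 applies. The map $T(w)=w+\tau m(w)$ is a bi-Lipschitz homeomorphism of $\mathbb C$, with Jacobian $J>0$ almost everywhere.

Since $2\partial u=m$ and $\tau L<1$, the function $\phi(w)=u(w)+\operatorname{Re}\big((w-z)^2\big)/(2\tau)$ is convex on horizontal lines and concave on vertical lines. It is stationary at $w_0=T^{-1}(z)$.

Every admissible path meets the horizontal line through $w_0$, and the vertical line through $w_0$ is admissible. Hence $W_\tau(z)=\phi(w_0)$. Differentiating gives
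$$2\partial W_\tau(z)=\frac{z-T^{-1}(z)}\tau .$$
Almost everywhere, $(\bar\partial T^{-1})\circ T=-\bar\partial T/J=-\pi\tau f/J$. So the density of $\Delta W_\tau=\frac1\pi\bar\partial(2\partial W_\tau)$ at $T(w)$ is $f(w)/J(w)$. This is the density of the push-forward. ∎

### Corollary 5

We may assume $\tau=c_1-c_0\ne0$. Put $Y_{j,n}=M_n+Z_n(s,c_j)$ and $p_{j,n}(z)=\det(z-Y_{j,n})$ for $j=0,1$. Let $y_j$ be the limit of $Y_{j,n}$ in $*$-moments, which exists by asymptotic freeness.

The matrix $Z_n(s,c_j)$ is distributed as a rotated GUE matrix plus an independent Ginibre matrix of variance $s-|c_j|>0$. By Śniady's theorem [S], the eigenvalue distribution of $Y_{j,n}$ therefore converges almost surely to the Brown measure of $y_j$. This measure has a planar density [BYZ], and its logarithmic potential is $u_j(z)=\operatorname{tr}\log|z-y_j|$. The matrix norms are almost surely bounded, so $p_{j,n}\rightsquigarrow u_j$.

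Write $W_\tau[u]$ for the expression (2), which is monotone in $u$. By Proposition 8, almost surely,
$$q_n:=e^{-\tau\partial^2/2n}p_{0,n}\rightsquigarrow W_\tau[u_0],\qquad\tilde q_n:=e^{\tau\partial^2/2n}p_{1,n}\rightsquigarrow W_{-\tau}[u_1].$$

The Hall–Ho identity [HH, Theorem 2.7] states that $\mathbb E|q_n(z)|^2=\mathbb E|p_{1,n}(z)|^2$. We bound the right side by regularizing the determinant, as in [A]. For $\delta>0$, the function
$$h(Y)=\log\det(|z-Y|^2+\delta^2)$$
is $(\sqrt n/\delta)$-Lipschitz in the Hilbert–Schmidt norm. Gaussian concentration gives
$$\mathbb E|p_{1,n}(z)|^2\le\mathbb E\,e^{h(Y_{1,n})}\le\exp\big(\mathbb E\,h(Y_{1,n})+C/\delta^2\big).$$
Letting $n\to\infty$ and then $\delta\to0$, we obtain $\limsup\frac1{2n}\log\mathbb E|q_n(z)|^2\le u_1(z)$.

Markov's inequality, Borel–Cantelli, Fubini's theorem and (P2) now give $W_\tau[u_0]\le u_1$. By symmetry, $W_{-\tau}[u_1]\le u_0$.

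Finally, apply the upper bound (a) to $\tilde q_n$, whose heat evolution is $p_{1,n}$. Its proof used only convergence of the normalized logarithms and a bound of the form $C^n(1+|w|)^n$. We get
$$u_1\le W_\tau\big[W_{-\tau}[u_1]\big]\le W_\tau[u_0]\le u_1 .$$
Thus $q_n\rightsquigarrow u_1$, and taking Laplacians completes the proof. ∎
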